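\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{question}[definition]{Question}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\R}{\mathcal{R}}
\newcommand{\rdot}{\cdot_{\R}}
\newcommand{\eps}{\varepsilon}

\title{On restricted product sets in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-8ex}

\begin{abstract}
Let $A,B$ be finite non-empty subsets of a group $G$, and let $p(G)$ be the least order of a non-trivial finite subgroup of $G$. The Erd\H{o}s--Heilbronn problem asks how few products $ab$ with $a\in A$, $b\in B$ and $a\ne b$ there can be. For finite groups, Balister and Wheeler proved the lower bound $\min\{p(G),|A|+|B|-3\}$.

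We prove the lower bound $\min\{p(G)-1,|A|+|B|-3\}$ in every group, provided that one of the sets is larger than an absolute constant. The term $p(G)-1$ is best possible. The proof adapts a strategy of Ouyang for $\Fp$: either boundedly many translates of $A$ already cover more than is needed, or the problem can be moved to a cyclic group.

The same dichotomy shows that in a torsion-free group $|AB|\ge |A|+|B|+r$ whenever $|A|\ge Cr^2$ and $B$ lies in no coset of a cyclic subgroup. This determines the order of a threshold that B\"or\"oczky, P\'alfy and Serra had placed between $r^2$ and $r^6$. We also extend the few-translates theorem of Bollob\'as, Leader and Tiba to all torsion-free groups.
\end{abstract}

\section{Introduction}

For finite non-empty subsets $A,B$ of a group $G$, write $AB=\{ab\colon a\in A,\ b\in B\}$. Let $p(G)$ be the least order of a non-trivial finite subgroup of $G$, with $p(G)=\infty$ if $G$ is torsion-free. By a theorem of Kemperman~\cite{Kem56}, the Cauchy--Davenport inequality holds in every group, in the form
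\begin{equation}\label{eq:CD}
|AB|\ge\min\{p(G),\,|A|+|B|-1\}.
\end{equation}
We study what remains of this inequality when a few pairs $(a,b)$ may not be used.

The basic case, in which the pairs with $a=b$ are excluded, is the Erd\H{o}s--Heilbronn problem. In $\Fp$ it was solved by Dias da Silva and Hamidoune~\cite{DH94} and by Alon, Nathanson and Ruzsa~\cite{ANR96}. K\'arolyi~\cite{Kar04} treated the case $A=B$ in abelian groups, and a finer conjecture of Lev for abelian groups has recently been proved in~\cite{Three26}. Following Lev~\cite{Lev00}, we allow general restrictions.

\begin{definition}[Restricted product set]
For a set $\R\subseteq A\times B$ of forbidden pairs, let
\[ A\rdot B=\{ab\colon a\in A,\ b\in B,\ (a,b)\notin\R\}. \]
\end{definition}

For finite groups the problem was settled by Balister and Wheeler, who also allowed an automorphism in the restriction. We state their result after a change of variable.

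\begin{theorem}[\cite{BW09}]\label{thm:BW}
Let $A,B$ be non-empty subsets of a finite group $G$, and let $\theta$ be an automorphism of $G$. Then
\[ |\{ab\colon a\in A,\ b\in B,\ a\ne\theta(b)\}|\ge\min\{p(G)-1,\,|A|+|B|-3\}. \]
If $\theta$ has odd order, then $p(G)-1$ may be replaced by $p(G)$.
\end{theorem}

Their proof uses the Feit--Thompson theorem and induction along a normal series, and neither is available in a general group. The easy proof for $\Z$, which uses extreme elements, does not extend either: some torsion-free groups contain finite sets for which no product is uniquely represented~\cite{RS87}. To our knowledge, the following question has been open even for torsion-free groups.

\begin{question}\label{q:EH}
Does the Erd\H{o}s--Heilbronn inequality hold in every group?
\end{question}

One difficulty is that little is known about pairs for which \eqref{eq:CD} is nearly an equality. Call a set \emph{linear} if it lies in a coset of a cyclic subgroup, finite or infinite. Brailovsky and Freiman~\cite{BF90} described the cases of equality in torsion-free groups, and B\"or\"oczky, P\'alfy and Serra obtained a stability version.

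\begin{theorem}[\cite{BPS12}]\label{thm:BPS}
For each integer $r\ge1$ there is a least integer $c(r)$ with the following property. If $A,B$ are finite subsets of a torsion-free group, $B$ is not linear and $|A|\ge c(r)$, then $|AB|\ge|A|+|B|+r$. Moreover $c(r)=\Omega(r^2)$ and $c(r)=O(r^6)$.
\end{theorem}

They improved the upper bound to $O(r^3)$ within groups having the unique product property, and left the true order of $c(r)$ open.

Our approach comes from $\Fp$. Bollob\'as, Leader and Tiba~\cite{BLT22} showed that, under suitable conditions on the sizes, boundedly many translates of $A$ attain the Cauchy--Davenport bound; see also~\cite{FLPZ24,JM23}. They applied this to restricted sums. Ouyang~\cite{Ouy25} then proved Lev's conjecture on sums restricted by a matching, for large $p$ and $|A|+|B|\le(1-\eps)p$, by the following dichotomy. If a few translates cover sufficiently more than $|A|+|B|-1$ elements, then a relation of bounded degree cannot destroy the surplus. If they do not, then the pair is rectifiable and the problem is one about integers. We establish a dichotomy of this kind in every group.

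\subsection{Results}

Our first result answers Question~\ref{q:EH} for all sufficiently large sets, with a threshold that does not depend on the group. We do not settle the case in which both sets are below this threshold.

\begin{theorem}[Arbitrary groups]\label{thm:EH}
There is an absolute constant $n_1$ such that the following holds. Let $G$ be a group, $\theta$ an automorphism of $G$, and $A,B\subseteq G$ finite non-empty sets with $\max\{|A|,|B|\}\ge n_1$. Then
\[ |\{ab\colon a\in A,\ b\in B,\ a\ne\theta(b)\}|\ge\min\{p(G)-1,\,|A|+|B|-3\}. \]
\end{theorem}

The second result determines the order of the threshold in Theorem~\ref{thm:BPS}.

\begin{theorem}[Torsion-free groups]\label{thm:BM}
There are absolute constants $\eta>0$ and $n_0$ such that the following holds. If $A,B$ are finite subsets of a torsion-free group, $B$ is not linear and $|A|\ge n_0$, then
\[ |AB|\ge|A|+|B|+\eta\sqrt{|A|\cdot\min\{|A|,|B|\}}. \]
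In particular, $c(r)=\Theta(r^2)$.
\end{theorem}

In torsion-free groups we can also handle arbitrary relations of bounded degree. The bounds match those known for $\Z$.

\begin{theorem}[Torsion-free groups]\label{thm:TF}
There are absolute constants $L_1$ and $\beta$ such that the following holds for all finite non-empty subsets $A,B$ of a torsion-free group with $|B|\le|A|$.

(i) Some $B'\subseteq B$ with $|B'|\le L_1$ satisfies $|AB'|\ge|A|+|B|-1$.

(ii) Let $\Delta\ge1$ be an integer with $|A|\ge\beta\Delta$. If $\R\subseteq A\times B$ has degree at most $\Delta$ on $B$, then $|A\rdot B|\ge|A|+|B|-3\Delta$. If it has degree at most $\Delta$ on both $A$ and $B$, then $|A\rdot B|\ge|A|+|B|-1-2\Delta$.
\end{theorem}

All three theorems follow from the next one.

\begin{theorem}[Dichotomy]\label{thm:main}
There are absolute constants $\alpha,\eta\in(0,\frac12)$, $L$ and $n_0\ge4$ such that the following holds. Let $A,B$ be finite non-empty subsets of a group $G$ with
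\[ |B|\le|A|,\qquad |A|\ge n_0,\qquad |A|+|B|\le p(G)+2. \]
Then either $B$ is linear, or some $B'\subseteq B$ with $|B'|\le L$ satisfies
\[ |AB'|\ge|A|+|B|+\eta\sqrt{|A||B|}. \]
If $|B|\le\alpha|A|$, then in the second alternative we may take $|B'|=2$.
\end{theorem}

When $B$ is much smaller than $A$, this follows from a growth theorem of Tessera and Tointon~\cite{TT24} by a standard isoperimetric argument. The main work is to reduce sets of comparable size to that case.

Finally, we give examples showing that the bounds are tight. The first shows that the Balister--Wheeler bound for the restriction $a\ne b$ does not extend verbatim to infinite groups.

\begin{theorem}\label{thm:examples}
(i) For each odd prime $p$ there are a group $G$ with $p(G)=p$ and a set $A\subseteq G$ of size $p$ such that $|\{ab\colon a,b\in A,\ a\ne b\}|=p-1$.

(ii) For all integers $u\ge v\ge2$ there are non-linear sets $A,B\subseteq\Z^2$ of sizes $\binom{u+1}2$ and $\binom{v+1}2$ with $|A+B|<|A|+|B|+2\sqrt{|A||B|}$.
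\end{theorem}

\paragraph{Notations.}
We write $p=p(G)$ when the group is clear. Every prime dividing the order of a finite subgroup is at least $p$, so a non-trivial subgroup of order less than $p^2$ has prime order. A left coset of a cyclic subgroup is a right coset of a conjugate subgroup. Hence linearity has no side and is preserved by inversion. A non-empty set $B$ is linear exactly when $BB^{-1}$ generates a cyclic group, so a non-linear set has at least three elements. The \emph{degree} of an element in $\R$ is the number of pairs of $\R$ in which it occurs on the given side.

\paragraph{Paper organization.}
Section~\ref{sec:prelim} collects the tools. In Section~\ref{sec:proofs} we prove Theorem~\ref{thm:main} and deduce Theorems~\ref{thm:EH}--\ref{thm:TF}. The examples are in Section~\ref{sec:constructions}.

\section{Preliminaries}\label{sec:prelim}

We use the case $d=1$ of the main theorem of Tessera and Tointon, which sharpens a theorem of Breuillard, Green and Tao~\cite{BGT12}.

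\begin{theorem}[\cite{TT24}]\label{thm:TT}
There is an absolute constant $\kappa>0$ with the following property. Let $\Lambda$ be a group generated by a finite symmetric set $S$ containing the identity, and suppose that $|S^j|\le\kappa j^2|S|$ for some positive integer $j$. Then $\Lambda$ has normal subgroups $H\le\Gamma$ such that $H\subseteq S^j$, the quotient $\Gamma/H$ is cyclic, and $[\Lambda:\Gamma]\le2$.
\end{theorem}

We also need the triangle removal lemma.

\begin{theorem}[\cite{RS78}]\label{thm:removal}
For every $\xi>0$ there is $\zeta>0$ such that every graph on $M$ vertices with at least $\xi M^2$ edge-disjoint triangles has at least $\zeta M^3$ triangles.
\end{theorem}

The following results will deal with linear sets.

\begin{theorem}[{\cite[Theorem 1]{BLT22}, \cite[Theorem 1.5]{Ouy25}}]\label{thm:Z}
Let $A,B\subseteq\Z$ be finite and non-empty, with $|B|\le|A|$.

(i) There are $b_1,b_2,b_3\in B$ with $|A+\{b_1,b_2,b_3\}|\ge|A|+|B|-1$.

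(ii) If $\R$ has degree at most $\Delta\ge1$ on $B$, then the restricted sumset has at least $|A|+|B|-3\Delta$ elements. If $\R$ has degree at most $\Delta$ on both sides, it has at least $|A|+|B|-1-2\Delta$ elements.
\end{theorem}

\begin{lemma}\label{lem:rectify}
If $A,B\subseteq G$ are finite and $B$ lies in a coset of an infinite cyclic subgroup, then $(A,B)$ is rectifiable. That is, there are injections $f\colon A\to\Z$ and $f'\colon B\to\Z$ such that $a_1b_1=a_2b_2$ if and only if $f(a_1)+f'(b_1)=f(a_2)+f'(b_2)$.
\end{lemma}

\begin{proof}
Let $B\subseteq\langle g\rangle y$, and let $x_1,\dots,x_s$ represent the left cosets of $\langle g\rangle$ that meet $A$. Put $f(x_ig^u)=iM+u$ and $f'(g^vy)=v$, where $M$ is a sufficiently large integer.
\end{proof}

\begin{lemma}\label{lem:cosets}
Let $\Gamma\le G$, and let $X,Y\subseteq G$ be finite and non-empty with $|X|+|Y|\le p+2$.

(i) If $X$ lies in one left coset of $\Gamma$ and $Y$ meets at least two right cosets, then $|XY|\ge2|X|+|Y|-2$.

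(ii) If $Y$ lies in one right coset of $\Gamma$ and $X$ meets at least two left cosets, then $|XY|\ge|X|+2|Y|-2$.
\end{lemma}

\begin{proof}
For (i), let $Y_1,\dots,Y_s$ be the non-empty intersections of $Y$ with right cosets of $\Gamma$. The sets $XY_i$ are disjoint. Since $s\ge2$, we have $|X|+|Y_i|-1\le p$, and \eqref{eq:CD} gives $|XY|\ge s(|X|-1)+|Y|$. Part (ii) follows by taking inverses.
\end{proof}

The last tool is Hamidoune's method of atoms~\cite{Ham13}, in the weighted form described by Tao~\cite{Tao13}. Unlike \eqref{eq:CD}, it puts no upper bound on $|Y|$. This is what allows us to work with $|A|+|B|$ as large as $p+2$.

\begin{lemma}\label{lem:atom}
Let $0<\eps<1$ with $\eps p\ge1$, and let $X\subseteq G$ be finite and non-empty with $|X|\le p$. Then either $X$ lies in a left coset of a subgroup of prime order, or
\[ |XY|\ge|X|+(1-\eps)|Y|-1\quad\text{for every finite non-empty }Y\subseteq G. \]
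\end{lemma}

\begin{proof}
Put $F(Y)=|XY|-(1-\eps)|Y|$. This function is invariant under right translation, and
\begin{equation}\label{eq:submod}
F(Y\cap Z)+F(Y\cup Z)\le F(Y)+F(Z).
\end{equation}
Since $F(Y)\ge\eps|Y|$, it takes only finitely many values below any given bound. So it attains a minimum over finite non-empty sets. Let $H$ be a minimizer of least size, translated so that $1\in H$. For $h\in H$ the set $H\cap Hh^{-1}$ is non-empty, so by \eqref{eq:submod} it is a minimizer. Hence $Hh^{-1}=H$, and $H$ is a subgroup.

If $H$ is trivial, then $F(Y)\ge F(\{1\})>|X|-1$ for every $Y$, as required. Otherwise $|H|\ge p\ge|X|$. From $F(H)\le F(\{1\})<|X|$ we get $|XH|<2|H|$, so $X$ lies in one left coset of $H$. We also get $|H|<|X|/\eps\le p^2$, so $H$ has prime order.
\end{proof}

\section{Proofs}\label{sec:proofs}

Throughout this section, $n=|A|$ and $k=|B|$.

We begin with two translates. The passage from growth to isoperimetry in the next proof is standard; compare Coulhon and Saloff-Coste~\cite{CS93}. Fix $\alpha\in(0,\frac1{144})$ by
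\[ 2\sqrt\alpha=\tfrac13\Bigl(\sqrt{3/(2\kappa)}+2\Bigr)^{-1}. \]

\begin{lemma}\label{lem:two}
If $k\le n\le p$ and $B$ is not linear, then there are $b,b'\in B$ with
\[ |A\{b,b'\}|\ge n+2\sqrt{\alpha nk}. \]
\end{lemma}

\begin{proof}
Note that $p\ge k\ge3$. Put $S=BB^{-1}$, $N(g)=|Ag\setminus A|$ and $\lambda=\max_{s\in S}N(s)$. Then $N(gh)\le N(g)+N(h)$ and $|A\{b,b'\}|=n+N(bb'^{-1})$. Let $j=\lceil\sqrt{3n/(2\kappa k)}\,\rceil$. Since $j+1\le(\sqrt{3/(2\kappa)}+2)\sqrt{n/k}$, it suffices to prove that $(j+1)\lambda>n/3$.

Suppose not. Then $|A\cap Ag|\ge2n/3$ for every $g\in S^{j+1}$. As $\sum_{g\in G}|A\cap Ag|=n^2$, we obtain
\[ |S^j|\le|S^{j+1}|\le 3n/2\le\kappa j^2k\le\kappa j^2|S|. \]
Let $H\le\Gamma\le\Lambda=\langle S\rangle$ be given by Theorem~\ref{thm:TT}.

If $H$ is non-trivial, then $p\le|H|\le3n/2<p^2$, so $H$ is cyclic. Since $B$ is not linear, there is $s\in S\setminus H$. Then $H\cup Hs\subseteq S^{j+1}$ gives $2p\le3n/2$, which is impossible.

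Thus $\Gamma$ is cyclic. We claim that $\Lambda$ is cyclic too, which contradicts the assumption on $B$. The group $\Lambda$ has no element of order $2$. If it is finite, it has odd order and so equals $\Gamma$. Suppose it is infinite and $t\in\Lambda\setminus\Gamma$. If conjugation by $t$ inverted $\Gamma\cong\Z$, it would invert $t^2\in\Gamma$, forcing $t^2=1$. So $\Lambda$ is abelian. Its torsion subgroup embeds in $\Lambda/\Gamma$ and is therefore trivial. Hence $\Lambda\cong\Z$.
\end{proof}

For sets of comparable size, we first pass from a set containing almost all products to a complete product set. For abelian groups this is a theorem of Shao~\cite{Sha19}. The graph in the proof is of the kind used by Kr\'al', Serra and Vena~\cite{KSV09}.

\begin{lemma}\label{lem:clean}
For every $\eps\in(0,1)$ there is $\delta\in(0,\eps/8]$ such that the following holds. Suppose that $\alpha n\le k\le n$, and that $C\subseteq G$ satisfies $|C|\le3n$ and $|Ab\setminus C|\le\delta n$ for every $b\in B$. Then there are $A_0\subseteq A$ and $B_0\subseteq B$ with
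\[ |A\setminus A_0|\le\eps n,\qquad |B\setminus B_0|\le\eps n,\qquad |A_0B_0\setminus C|\le\eps n. \]
\end{lemma}

\begin{proof}
Call $(a,b)\in A\times B$ \emph{bad} if $ab\notin C$. There are at most $\delta nk$ bad pairs. Let $A_1$ be the set of elements of $A$ that lie in at most $k/4$ of them. Then $|A\setminus A_1|\le4\delta n\le\eps n/2$.

For $a,a'\in A_1$, at least $k/2$ elements $b$ satisfy $ab,a'b\in C$, and $aa'^{-1}=(ab)(a'b)^{-1}$. For $a\in A_1$ and $b\in B$, at least $\frac34k(1-2\delta)n\ge nk/2$ pairs $(a',b')\in A\times B$ satisfy $ab',a'b',a'b\in C$, and $ab=(ab')(a'b')^{-1}(a'b)$. Counting representations gives
\[ |A_1A_1^{-1}|\le\frac{2|C|^2}{k}\le\frac{18n}\alpha,\qquad |A_1B|\le\frac{2|C|^3}{nk}\le\frac{54n}\alpha. \]

Form a tripartite graph on disjoint copies of $U=A_1A_1^{-1}$, $V=A_1$ and $W=A_1B$. For $u\in U$, $v\in V$ and $w\in W$, join $u$ to $v$ if $u^{-1}v\in A$, join $v$ to $w$ if $v^{-1}w\in B$, and join $u$ to $w$ if $u^{-1}w\notin C$. The number $M$ of vertices satisfies $n/2\le M\le73n/\alpha$. A triangle is determined by $v$ and a bad pair, so there are at most $\delta n^3\le8\delta M^3$ triangles.

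Choose a maximal family of bad pairs $(a_1,b_1),\dots,(a_s,b_s)\in A_1\times B$ such that the $a_i$ are distinct, the $b_i$ are distinct, and the products $a_ib_i$ are distinct. The triangles
\[ (va_i^{-1},\,v,\,vb_i),\qquad v\in A_1,\ 1\le i\le s, \]
are edge-disjoint, because each edge determines $i$ and then $v$. If $s>\eps n/2$, there are at least $\frac\eps4(\alpha/73)^2M^2$ of them. This contradicts Theorem~\ref{thm:removal} when $\delta$ is small enough, so $s\le\eps n/2$.

Delete the $a_i$ from $A_1$ and the $b_i$ from $B$ to obtain $A_0$ and $B_0$. By maximality, each element of $A_0B_0\setminus C$ is one of the products $a_ib_i$.
\end{proof}

The next lemma is the main step. We shrink $B$, keeping \eqref{eq:CD} nearly tight, until Lemma~\ref{lem:two} applies. We then carry the resulting cyclic structure to $A$, and from $A$ to all of $B$. Shrinking by intersections of translates goes back to Kemperman~\cite{Kem56}, and was used in this approximate way by Tao~\cite{Tao18} in compact connected abelian groups.

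\begin{lemma}\label{lem:balanced}
There are absolute constants $\delta\in(0,\frac12)$ and $n_0$ such that the following holds. Suppose that $n\ge n_0$, $\alpha n\le k\le n$ and $n+k\le p+2$. If some $C\subseteq G$ satisfies
\[ |C|\le n+k+\delta n\qquad\text{and}\qquad |Ab\setminus C|\le\delta n\ \text{ for every }b\in B, \]
then $B$ is linear.
\end{lemma}

\begin{proof}
Set
\[ \gamma=\alpha/4,\qquad i_0=\lceil\log_{4/3}(1/\gamma)\rceil,\qquad \eps=\frac{\gamma^2}{480\cdot2^{i_0}}. \]
Take $\delta$ from Lemma~\ref{lem:clean}, and let $n_0$ be large in terms of these constants. In particular $p\ge n\ge1/\eps$. The sets $A_0,B_0$ supplied by Lemma~\ref{lem:clean} satisfy
\begin{equation}\label{eq:near}
|A_0B_0|\le|C|+\eps n\le|A_0|+|B_0|+4\eps n.
\end{equation}

\textbf{Step 1:} $A_0$ lies in a left coset of a cyclic subgroup.

By Lemma~\ref{lem:atom}, we may assume that
\[ e(Y):=|A_0Y|-|A_0|-(1-\eps)|Y|+1\ge0 \]
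for every finite non-empty $Y$. By \eqref{eq:near} we have $e(B_0)\le6\eps n$. By \eqref{eq:submod} and $e(Y\cup Yg)\ge0$,
\begin{equation}\label{eq:double}
e(Y\cap Yg)\le2e(Y)\qquad\text{whenever }Y\cap Yg\ne\varnothing.
\end{equation}

We claim that if $Y\subseteq B_0$ has size $m>\gamma n$ and $e(Y)\le n$, then some $g\in G$ satisfies
\begin{equation}\label{eq:window}
\frac{m^2}{20n}\le|Y\cap Yg|\le\frac{3m}4.
\end{equation}
Indeed, $|A_0Y|\le3n$. The identity $y^{-1}y'=(ay)^{-1}(ay')$ for $a\in A_0$ gives $|Y^{-1}Y|\le9n^2/|A_0|\le10n$. The function $g\mapsto|Y\cap Yg|$ is supported on $Y^{-1}Y$ and has sum $m^2$, so its values below $m^2/(20n)$ contribute at most $m^2/2$.

Suppose that \eqref{eq:window} never holds, and let $K=\{g\colon|Y\cap Yg|>3m/4\}$. Then $K$ contributes at least $m^2/2$ to the sum, so $m/2\le|K|\le4m/3$. If $g,h\in K$, then $|Y\cap Ygh|>m/2\ge m^2/(20n)$, and therefore $gh\in K$. Thus $K$ is a non-trivial finite subgroup. This gives $p\le4k/3<n+k-2$, a contradiction, and the claim is proved.

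Start from $B_0$, which has more than $\gamma n$ elements. Repeatedly replace $Y$ by $Y\cap Yg$, with $g$ as in \eqref{eq:window}, until $|Y|\le\gamma n$. This takes at most $i_0$ steps. By \eqref{eq:double}, every set along the way has $e(Y)\le2^{i_0}\cdot6\eps n=\gamma^2n/80$, so the claim keeps applying. The final set $Y$ satisfies $\gamma^2n/20\le|Y|\le\gamma n$. Hence $e(Y)\le|Y|/4$, and
\begin{equation}\label{eq:small}
|A_0Y|\le|A_0|+\tfrac54|Y|.
\end{equation}

We have $|Y|\le\alpha|A_0|$. If $Y$ were not linear, Lemma~\ref{lem:two} would give $|A_0Y|\ge|A_0|+2|Y|$, contrary to \eqref{eq:small}. So $Y$ lies in a right coset of a cyclic subgroup $\Gamma$. Since $|Y|\ge3$, Lemma~\ref{lem:cosets}(ii) and \eqref{eq:small} show that $A_0$ meets only one left coset of $\Gamma$.

\textbf{Step 2:} $B$ is linear.

Let $A_0\subseteq x\Gamma$ with $\Gamma$ cyclic, and suppose that $B$ meets two right cosets of $\Gamma$. Adding at most one element of $B$ to $B_0$, we obtain a set $B_1$ that meets two right cosets. It satisfies $|A_0B_1\setminus C|\le\eps n+\delta n$. By Lemma~\ref{lem:cosets}(i),
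\[ |C|\ge2|A_0|+|B_1|-2-2\eps n\ge2n+k-5\eps n-2>n+k+\delta n, \]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\delta$ and $n_0\ge4$ from Lemma~\ref{lem:balanced}, and put $\eta=\min\{\sqrt\alpha,\delta\}$ and $L=\lceil3/\delta\rceil+1$. Suppose that $B$ is not linear. Then $k\ge3$, so $n\le p$.

\textbf{Case 1:} $k\le\alpha n$.
Here $2\sqrt{\alpha nk}\ge k+\sqrt{\alpha nk}$, so the two elements given by Lemma~\ref{lem:two} suffice.

\textbf{Case 2:} $k>\alpha n$.
Start with $B'=\varnothing$. As long as $|AB'|\le n+k+\delta n$, Lemma~\ref{lem:balanced} with $C=AB'$ provides $b\in B$ with $|Ab\setminus AB'|>\delta n$, and we add it to $B'$. After at most $L$ steps we have $|AB'|>n+k+\delta n\ge n+k+\eta\sqrt{nk}$.
\end{proof}

Forbidden pairs now cost very little. Put $\beta=\max\{n_0,L/(\eta\sqrt\alpha)\}$.

\begin{corollary}\label{cor:relation}
Suppose that $k\le n$, $n+k\le p+2$ and $B$ is not linear. If $\R$ has degree at most $\Delta\ge1$ on $B$ and $n\ge\beta\Delta$, then $|A\rdot B|\ge n+k-2\Delta$.
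\end{corollary}

\begin{proof}
Take $B'$ from Theorem~\ref{thm:main}. Then $|A\rdot B|\ge|AB'|-\Delta|B'|$. If $k\le\alpha n$, use $|B'|=2$. Otherwise use $\eta\sqrt{nk}\ge\eta\sqrt\alpha\,n\ge L\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:EH}]
Take $n_1=\lceil\beta\rceil$ and $\R=\{(a,b)\colon a=\theta(b)\}$, which has degree at most $1$ on both sides. Replacing $(A,B,\theta)$ by $(B^{-1},A^{-1},\theta^{-1})$ if necessary, we may assume that $k\le n$.

A single translate gives $|A\rdot B|\ge n-1$, which suffices if $k\le2$ or $n\ge p$. In the remaining case, if $n+k>p+2$ we replace $B$ by a subset of size $p+2-n\ge3$. So we may assume that $k\ge3$ and $n+k\le p+2$, and we must prove that $|A\rdot B|\ge n+k-3$.

If $B$ is not linear, apply Corollary~\ref{cor:relation}. If $B$ lies in a coset of an infinite cyclic subgroup, apply Lemma~\ref{lem:rectify} and Theorem~\ref{thm:Z}(ii). It remains to treat the case in which $B$ lies in a right coset of a finite cyclic subgroup $\Gamma$.

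Let $A_1,\dots,A_s$ be the non-empty intersections of $A$ with left cosets of $\Gamma$. The sets $A_iB$ are disjoint and $k\ge3$, so it is enough to show that
\begin{equation}\label{eq:piece}
|A_i\rdot B|\ge|A_i|+k-3\qquad\text{for each }i.
\end{equation}
If $A_i\times B$ contains no forbidden pair, this follows from \eqref{eq:CD}. Otherwise choose $y\in B$ with $x=\theta(y)\in A_i$. Write $A_i=xX$ and $B=Yy$ with $X,Y\subseteq\Gamma$. The pair $(xu,vy)$ is forbidden exactly when $u=\psi(v)$, where $\psi(v)=\theta(y^{-1}vy)$ is an automorphism of $G$.

Let $\Gamma_0=\Gamma\cap\psi^{-1}(\Gamma)$. The subgroups $\Gamma_0$ and $\psi(\Gamma_0)$ of the finite cyclic group $\Gamma$ have the same order, so they coincide. The automorphism $\psi|_{\Gamma_0}$ extends to an automorphism $\varphi$ of $\Gamma$, since every unit modulo $|\Gamma_0|$ lifts to a unit modulo $|\Gamma|$. Every forbidden pair then satisfies $u=\varphi(v)$, and so
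\[ A_i\rdot B\supseteq x\,\{uv\colon u\in X,\ v\in Y,\ u\ne\varphi(v)\}\,y. \]
Since $|A_i|+k-3\le p-1\le p(\Gamma)-1$, Theorem~\ref{thm:BW} gives \eqref{eq:piece}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BM}]
If $k\le n$, this is Theorem~\ref{thm:main}. Suppose that $k>n$. If $A$ is not linear, apply Theorem~\ref{thm:main} to $(B^{-1},A^{-1})$. If $A\subseteq x\Gamma$ with $\Gamma$ cyclic, then $B$ meets at least two right cosets of $\Gamma$. Lemma~\ref{lem:cosets}(i) then gives $|AB|\ge2n+k-2\ge n+k+\eta n$.

It follows that $c(r)\le\max\{n_0,\lceil r^2/\eta^2\rceil\}$. The lower bound $c(r)=\Omega(r^2)$ is part of Theorem~\ref{thm:BPS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TF}]
If $B$ is linear and $k\ge2$, both parts follow from Lemma~\ref{lem:rectify} and Theorem~\ref{thm:Z}. The case $k=1$ is trivial. Suppose that $B$ is not linear. Then (ii) follows from Corollary~\ref{cor:relation}. For (i), use Theorem~\ref{thm:main} if $n\ge n_0$, and otherwise take $B'=B$ and use \eqref{eq:CD}. Thus $L_1=\max\{L,n_0\}$ works.
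\end{proof}

\section{Constructions}\label{sec:constructions}

The term $|A|+|B|-3$ in Theorem~\ref{thm:EH} is attained when $A=B$ is an interval of at least two integers and $\theta$ is the identity. For the term $p(G)-1$, we let an element of infinite order act by inversion. This imitates a dihedral group without creating an element of order $2$.

\begin{proof}[Proof of Theorem~\ref{thm:examples}(i)]
Let $G=\langle h,t\mid h^p=1,\ tht^{-1}=h^{-1}\rangle\cong\Z/p\Z\rtimes\Z$. All elements of finite order lie in $\langle h\rangle$, so $p(G)=p$. Take $A=\langle h\rangle t$. Since $(h^it)(h^jt)=h^{i-j}t^2$, the products of distinct elements of $A$ form the set $\langle h\rangle t^2\setminus\{t^2\}$.
\end{proof}

Lattice triangles show that the square root in Theorems~\ref{thm:BM} and~\ref{thm:main} has the correct order, whatever the ratio of the sizes.

\begin{proof}[Proof of Theorem~\ref{thm:examples}(ii)]
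Let $T_u=\{(x,y)\in\Z^2\colon x,y\ge0,\ x+y<u\}$, so that $|T_u|=\binom{u+1}2$. Take $A=T_u$ and $B=T_v$. Then $A+B=T_{u+v-1}$, and
\[ |A+B|=|A|+|B|+uv-u-v<|A|+|B|+2\sqrt{|A||B|}.\qedhere \]
\end{proof}

Taking $v=2$ and $u=r+1$ recovers the quadratic lower bound $c(r)>\binom{r+2}2$.

\section{Concluding Remarks}

We have not estimated the constants. They depend on Theorem~\ref{thm:TT} and on the removal lemma, so the threshold $n_1$ obtained here is very large. Below the threshold, a single translate gives the bound $|A|+|B|-n_1$. Hence the Erd\H{o}s--Heilbronn inequality holds for all sizes and in all groups up to an absolute additive constant. It remains open whether Theorem~\ref{thm:EH} holds with $n_1=1$.

Two further questions are whether one may take $L_1=3$ in Theorem~\ref{thm:TF}(i), as in $\Z$, and whether $c(r)/r^2$ has a limit.

\end{document}
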